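\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\title[A subexponential height gap]{A subexponential height gap in $\GL_d(\Qbar)$ and short vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

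\begin{document}

\begin{abstract}
By a theorem of Breuillard, a finite set $F\subset \GL_d(\Qbar)$ that does not generate a virtually solvable group has normalized height at least $\epsilon_d>0$. We show that one can take $\epsilon_d=\exp(-C\sqrt d\log^2 d)$. Over number fields of bounded degree we obtain $\exp(-C\log^3 d)$, and for neat groups over arbitrary number fields we obtain $d^{-C}$. The proofs study vectors of almost minimal height and give a new proof of Breuillard's theorem.
\end{abstract}

\maketitle

\section{Introduction}

Breuillard's height gap theorem \cite{Bre} provides a constant $\epsilon_d>0$ such that every finite subset of $\GL_d(\Qbar)$ of normalized height less than $\epsilon_d$ generates a virtually solvable group. It is the arithmetic input to the uniform Tits alternative \cite{Bre2}, the arithmetic Margulis lemma \cite{FHR} and the uniform spectral gaps of \cite{BB}. Chen, Hurtado and Lee \cite{CHL} found a second proof, based on almost laws, which Belolipetsky and Hurtado \cite{BH} refined for $\mathrm{PGL}_2$.

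Little is known about the size of the gap. Section 4 of \cite{CHL} notes that $\epsilon_d=O(1/d)$ and records Breuillard's question whether $\epsilon_d^{-1}$ can be taken polynomial in $d$. The lower bound given there is smaller than $|w|^{-2}$, where $|w|$ is the length of an almost law on $\mathrm U(d)$, and the estimate quoted for $|w|$ is of order $10^{10^d}$. Breuillard's proof is effective but states no bound (see \cite[Section 1.1]{BB}), and we know of no better explicit estimate.

In this article we prove a subexponential bound in general, a quasi-polynomial bound over fields of bounded degree, and a polynomial bound for neat groups.

\subsection{Definitions}

Let $K$ be a number field. For a place $v$ of $K$ above $p\le\infty$, let $|\cdot|_v$ extend the usual absolute value of $\Q_p$, and put $m_v=[K_v:\Q_p]/[K:\Q]$. Thus $\sum_{v|p}m_v=1$. The standard norm on $K_v^d$ is the Euclidean norm if $v|\infty$ and the supremum norm otherwise. For a finite set $F\subset\GL_d(K)$, let $\|F\|_v$ be the largest operator norm of an element of $F$, and let $R_v(F)=\lim_n\|F^n\|_v^{1/n}$. As in \cite{Bre}, the \emph{normalized height} of $F$ is\footnote{This is the formula given in Section 2 of \cite{CHL} and used in the proofs there. The introduction of \cite{CHL} takes the maximum over $F^n$ outside the sum over places. We do not consider that variant.}
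\[
\hhat(F)=\sum_v m_v\log^+R_v(F).
\]
It does not depend on $K$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $d\ge2$ and every finite set $F\subset\GL_d(\Qbar)$, either
\begin{enumerate}
\item the group $\langle F\rangle$ is virtually solvable, or
\item $\hhat(F)\ge\exp(-C\sqrt d\,\log^2d)$.
\end{enumerate}
\end{theorem}

The loss in this bound comes from eigenvalues that are roots of unity, and it shrinks when these are restricted. Write $\Q^{\rm ab}$ for the field generated by all roots of unity.

\begin{theorem}\label{thm:more}
There is an absolute constant $C$ with the following property. Let $K_0$ be a number field and let $F\subset\GL_d(K_0)$ be a finite set such that $\langle F\rangle$ is not virtually solvable.
\begin{enumerate}
\item If no element of $\langle F\rangle$ has two distinct eigenvalues whose quotient is a root of unity, then $\hhat(F)\ge d^{-C}$.
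\item In all cases $\hhat(F)\ge\exp(-C\log^3(kd))$, where $k=[K_0\cap\Q^{\rm ab}:\Q]$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not assume that $F$ is symmetric, and all constants are effective. The hypothesis of Theorem \ref{thm:more}(1) holds if $\langle F\rangle$ is \emph{neat}, meaning that the eigenvalues of each element generate a torsion-free group. So Breuillard's question has a positive answer for neat groups. We do not settle it in general.
\end{remark}

\subsection{Idea of the proof of Theorem \ref{thm:main}}

Suppose that $F\subset\SL_d(\Z)$ generates a Zariski dense subgroup and that $\hhat(F)$ is tiny. Then $F$ almost preserves a Euclidean norm, so words of moderate length send a shortest vector of $\Z^d$ to almost shortest vectors. By Zariski density, almost shortest vectors can therefore be found outside any small collection of proper subspaces.

Suppose also that some word $g$ of moderate length has finite order divisible by five primes $p$, and that no eigenvalue of $g$ has order divisible by two of them. Let $g_p$ be the $p$-part of $g$, and choose an almost shortest vector $u$ fixed by no $g_p$. The eigenspaces of $g$ are almost orthogonal, so $\sum_p|g_pu-u|^2$ is at most about $4|u|^2$. One of the five nonzero integer vectors $g_pu-u$ is then too short.

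In general the word $g$ is found by escaping from a Frobenius identity for traces. Three things can go wrong: $g$ may have an eigenvalue of infinite order, it may have a Jordan block, or the trace field may ramify at the chosen primes. In each case we find another polynomial in a suitable $g$ that shortens $u$.

\subsection{Organization of the article}
Section \ref{sec:back} contains the preliminaries on heights and short vectors. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:more} in Section \ref{sec:more}.

\section{Background}\label{sec:back}

Unless we say otherwise, implied constants are absolute. From now on $K$ is totally complex.

\subsection{Heights}

Let $h(\alpha)=\sum_vm_v\log^+|\alpha|_v$ be the Weil height. A number of small height is rarely close to $1$. Estimates of this kind go back to \cite{BM,Mig}, and in \cite{Bre} the same role is played by Bilu's equidistribution theorem.

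\begin{lemma}\label{lem:near}
Let $\alpha\in K\setminus\{0,1\}$ and let $n\ge2$ be an integer. Then
\[
\sum_{v|\infty}m_v\log^+\frac1{3n|1-\alpha|_v}\le\frac{\log n}{n-1}+nh(\alpha).
\]
If $\alpha$ is not a root of unity, the same bound holds for $\sum_{v\nmid\infty}m_v\log^+|1-\alpha|_v^{-1}$.
\end{lemma}

\begin{proof}
If $\alpha$ is a root of unity of order less than $n$, the first sum is zero. Otherwise
\[
\Delta=\det(\alpha^{ij})_{0\le i,j<n}=\prod_{i<j}(\alpha^j-\alpha^i)\ne0.
\]
Put $N=\binom n2$. Hadamard's inequality gives $|\Delta|_v\le n^{n/2}\max(1,|\alpha|_v)^{nN}$, and the factor $n^{n/2}$ can be dropped at finite places. If $v|\infty$ and $3n|1-\alpha|_v<1$, the product expression gives $|\Delta|_v\le(3n|1-\alpha|_v)^N$. If $v\nmid\infty$ and $|1-\alpha|_v<1$, it gives $|\Delta|_v\le|1-\alpha|_v^N$. Apply the product formula to $\Delta$ and divide by $N$.
\end{proof}

An \emph{adelic norm} on $K^D$ is a family of norms $|\cdot|_v$ on the spaces $K_v^D$ which are Hermitian for $v|\infty$, ultrametric for $v\nmid\infty$, and standard for almost all $v$. Given one, put
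\[
H(u)=\sum_vm_v\log|u|_v,\qquad \ell(g)=\sum_vm_v\log\|g\|_v
\]
for $u\in K^D\setminus\{0\}$ and $g\in\SL_D(K)$, where $\|g\|_v\ge1$ is now the operator norm for $|\cdot|_v$. Then $\ell(gg')\le\ell(g)+\ell(g')$ and $H(gu)\le\ell(g)+H(u)$. The function $H$ is bounded below, because it differs from the Weil height on projective space by a bounded amount.

\begin{definition}
Let $D\ge2$. A finite set $S\subset\SL_D(\Qbar)$ containing $1$ is \emph{$\eta$-small} if
\begin{enumerate}
\item the monoid $S^*=\bigcup_nS^n$ is Zariski dense in a connected almost simple group $G$ that acts irreducibly on $\Qbar^D$, and
\item for every sufficiently large number field $K$, there is an adelic norm on $K^D$ with $\ell(s)\le\eta$ for all $s\in S$.
\end{enumerate}
\end{definition}

The trace is not constant on such a group $G$, since $G$ contains a nontrivial torus. The next proposition combines the norms of Rota and Strang \cite{RS} with the Binet--Legendre ellipsoid (see \cite{MT}).

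\begin{proposition}\label{prop:red}
Let $F\subset\GL_d(\Qbar)$ be finite, suppose that $\Gamma=\langle F\rangle$ is not virtually solvable, and let $\eta>8d^7\hhat(F)$.
\begin{enumerate}
\item There is an $\eta$-small set with $D\le d$.
\item There is an $\eta$-small set $S$ with $D\le d^2$ such that every eigenvalue of an element of $S^*$ is a quotient of two eigenvalues of an element of $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Adding $1$ to $F$ replaces $R_v(F)$ by $\max(1,R_v(F))$, so we may assume $1\in F$. The Lie algebra of the Zariski closure of $\Gamma$ is not solvable. Its quotient by its radical has at most $d^2/3$ simple ideals; let $\gfrak$ be one of them. Let $\Gamma_0\le\Gamma$ consist of the elements that preserve $\gfrak$ and act on it by inner automorphisms. As $|\mathrm{Out}(\gfrak)|\le6$, its index $j$ is at most $2d^2$. Its image in the adjoint group of $\gfrak$ is Zariski dense.

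The set $S_0=\Gamma_0\cap F^{2j}$ generates $\Gamma_0$. Indeed, the directed Schreier graph is strongly connected, so for each coset $x$ there are words $a_x,b_x\in F^{j-1}$ leading from the trivial coset to $x$ and back. The Schreier generators are $a_xfa_{xf}^{-1}=(a_xfb_{xf})(a_{xf}b_{xf})^{-1}$ with $f\in F$.

Let $\tilde G$ be the simply connected group with Lie algebra $\gfrak$, and let $\rho$ be a nontrivial irreducible representation of $\tilde G$, of dimension $D$. For (1) we choose $D\le d$, which is possible because $\gfrak$ embeds in $\mathfrak{gl}_d$ by Levi's theorem. For (2) we choose $\rho=\Ad$. Lift the action of each $s\in S_0$ on $\gfrak$ to an element $\tilde s\in\tilde G(\Qbar)$, with $\tilde1=1$, and put $S=\{\rho(\tilde s):s\in S_0\}$. The Zariski closure of a submonoid of an algebraic group is a subgroup, so $S^*$ is dense in $G=\rho(\tilde G)$. The claim about eigenvalues in (2) holds because $\gfrak$ is a subquotient of $M_d$ under conjugation by $\Gamma_0$.

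It remains to construct the norms. Take $K$ so large that all these objects are defined over $K$ and $\tilde G$ is split. At the finite places where $S$ is integral we use the standard norm. For every place $v$ and every $s\in S_0$ put
\[
c_v(s)=2jd\log R_v(F)-\log|\det s|_v .
\]
Then $c_v(s)\ge0$ and $\sum_vm_vc_v(s)=2jd\,\hhat(F)$.

Fix $\varepsilon>0$ and one of the finitely many remaining places $v$. In this paragraph norms are standard, and implied constants may depend on everything except $w$ and $x$. For a word $w=s_1\cdots s_n$ in $S_0$, with $\tilde w=\tilde s_1\cdots\tilde s_n$, we have
\[
\|\Ad\tilde w\|\ll\|w\|\|w^{-1}\|\le\|w\|^d/|\det w|_v\ll\exp\sum_i(c_v(s_i)+\varepsilon).
\]
Moreover $\|\rho(x)\|\ll\|\Ad x\|^D$ for $x\in\tilde G(K_v)$. By the Cartan decomposition it suffices to check this on a split maximal torus. There it holds because $\det\rho=1$ and any two weights of $\rho$ differ by a sum of fewer than $D$ roots. Hence
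\[
|y|'=\sup_{n\ge0,\ s_i\in S_0}|\rho(\tilde s_1\cdots\tilde s_n)y|\,\exp\Big(-D\sum_i(c_v(s_i)+\varepsilon)\Big)
\]
is a norm for which $\rho(\tilde s)$ has operator norm at most $e^{D(c_v(s)+\varepsilon)}$. If $v$ is finite, this norm is ultrametric and we keep it.

If $v|\infty$, let $B\subset\C^D$ be the unit ball of $|\cdot|'$, and define a Hermitian form on the dual space by $q(\xi)=\int_B|\xi(y)|^2dy$. If $\det g=1$ and $gB\subset tB$, then
\[
q(\xi\circ g)=\int_{gB}|\xi|^2\le\int_{tB}|\xi|^2=t^{2D+2}q(\xi).
\]
So $\|g\|_v\le t^{D+1}$ for the Hermitian norm dual to $q$. Summing over the places gives
\[
\ell(\rho(\tilde s))\le2jd\,D(D+1)\hhat(F)+o(1)\le8d^7\hhat(F)+o(1)\qquad(\varepsilon\to0).\qedhere
\]
\end{proof}

\subsection{Short vectors}

Say that $f:S^*\to\Qbar$ has \emph{size at most $N$} if it is the composition of a monoid homomorphism $\pi:S^*\to M_N(\Qbar)$ with a linear form. Sizes add under sums of functions and multiply under products. We use the linear form of the escape lemma of Eskin, Mozes and Oh \cite{EMO}; compare \cite{BB}.

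\begin{lemma}\label{lem:escape}
If $1\in S$ and $f\ne0$ has size at most $N$, then $f(g)\ne0$ for some $g\in S^{N^2}$.
\end{lemma}

\begin{proof}
The spans of the sets $\pi(S^n)$ in $M_N(\Qbar)$ increase strictly with $n$ until they become constant.
\end{proof}

\begin{definition}
Fix an adelic norm on $K^D$. A nonzero vector $u\in K^D$ is \emph{short} if $H(u')\ge H(u)-1/100$ for all nonzero $u'\in K^D$.
\end{definition}

\begin{lemma}\label{lem:avoid}
Let $S$ be $\eta$-small, with a corresponding adelic norm on $K^D$. If $D^{2n}\eta\le1/200$, then the short vectors are not contained in a union of $n$ proper subspaces.
\end{lemma}

\begin{proof}
Choose $u_0$ with $H(u_0)\le\inf H+1/200$, and let $\xi_1,\dots,\xi_n$ be nonzero linear forms. Since $G$ is connected and irreducible on $\Qbar^D$, the function $\prod_i\xi_i(xu_0)$ is not identically zero on $G$, hence not on $S^*$. Its size is at most $D^n$, so it is nonzero at some $x\in S^{D^{2n}}$. Then $\ell(x)\le1/200$, and $xu_0$ is short.
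\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The spectrum seen by a short vector}\label{sub:one}

Let $C_1$ be a large absolute integer and let $C_0=6C_1$. Fix an adelic norm on $K^D$, a short vector $u$, and $g\in\SL_D(K)$ with eigenvalues in $K$ and
\[
\ell(g)\le D^{-C_0}.
\]
In particular $D\ell(g)\le1/100$. Put $t_v=\log\|g\|_v$. Every eigenvalue of $g$ satisfies $e^{-Dt_v}\le|\lambda|_v\le e^{t_v}$, so $h(\lambda/\mu)\le2D\ell(g)$ for any two eigenvalues $\lambda,\mu$.

Let $E=K[g]u$. All operators below are restricted to $E$. Let $X$ be the set of eigenvalues of $g$ on $E$, let $E=\bigoplus_{\lambda\in X}E_\lambda$ be the decomposition into generalized eigenspaces, and write $y=\sum y_\lambda$ accordingly. Thus $X$ consists of the eigenvalues at which $u$ has a nonzero component. Let $b_\lambda$ be the least $b$ with $(g-\lambda)^bu_\lambda=0$.

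If $X=A\sqcup B$, the projection onto $\bigoplus_{\lambda\in A}E_\lambda$ is
\begin{equation}\label{eq:proj}
P_A=1-\prod_{\lambda\in A}\bigg(1-\prod_{\mu\in B}\Big(\frac{g-\mu}{\lambda-\mu}\Big)^D\bigg)^D.
\end{equation}
For $v|\infty$, triangularizing $g|_{E_\lambda}$ in an orthonormal basis and computing Hilbert--Schmidt norms gives
\begin{equation}\label{eq:nil}
\|(g-\lambda)|_{E_\lambda}\|_v^2\le D(e^{2t_v}-|\lambda|_v^2).
\end{equation}
We also use the norm $|y|_{*v}=(\sum_\lambda|y_\lambda|_v^2)^{1/2}$. For $Y\in K[g]$ with $Yu\ne0$, put
\[
\delta_\infty(Y)=\sum_{v|\infty}m_v\log\frac{|Yu|_{*v}}{|u|_{*v}},\qquad
\delta_f(Y)=\sum_{v\nmid\infty}m_v\log\frac{|Yu|_v}{|u|_v}.
\]

\begin{lemma}\label{lem:key}
We have $\delta_\infty(Y)+\delta_f(Y)\ge-1/20$.
\end{lemma}

\begin{proof}
For $v|\infty$ let $\kappa_v=\sup_{y\ne0}\big|\log(|y|_{*v}/|y|_v)\big|$. Since $H(Yu)\ge H(u)-1/100$, it suffices to prove that $\sum_{v|\infty}m_v\kappa_v\le1/100$. We may assume $|X|\ge2$. Put $n=D^{C_1}$, so that $\ell(g)\le n^{-6}$, and
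\[
z_v=\max_{\lambda\ne\mu}\log^+\frac1{3n|1-\lambda/\mu|_v}.
\]
Lemma \ref{lem:near} gives $\sum_{v|\infty} m_vz_v\ll D^3n^{-1}\log n$. Call $v$ \emph{bad} if $z_v\ge1$ or $t_v\ge n^{-4}$. The bad places have total weight $\ll D^3n^{-1}\log n$. By \eqref{eq:proj},
\[
\kappa_v\le\log D+\max_\lambda\log\|P_{\{\lambda\}}\|_v\ll D^3(Dt_v+z_v+\log n).
\]
So the bad places contribute $\ll D^6n^{-1}\log^2n$.

Suppose that $v$ is not bad, and let $y\in E_\lambda\otimes K_v$ and $y'\in E_\mu\otimes K_v$ be unit vectors, with $\lambda\ne\mu$. The singular values of $g$ lie in $[e^{-Dt_v},e^{t_v}]$. Together with \eqref{eq:nil} this gives
\[
\langle y,y'\rangle=\langle gy,gy'\rangle+O(Dt_v)=(\lambda/\mu)\langle y,y'\rangle+O(D\sqrt{t_v}).
\]
As $|1-\lambda/\mu|_v\ge1/(9n)$, we get $|\langle y,y'\rangle|\ll D/n$, and so $\kappa_v\ll D^2/n$. The lemma follows when $C_1$ is large.
\end{proof}

\begin{corollary}\label{cor:split}
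If $X=A\sqcup B$ with $A,B$ nonempty, then $\delta_f(P_A)+\delta_f(P_B)\ge1/2$.
\end{corollary}

\begin{proof}
We have $|P_Au|_{*v}|P_Bu|_{*v}\le\frac12|u|_{*v}^2$, so $\delta_\infty(P_A)+\delta_\infty(P_B)\le-\log2$. Now apply Lemma \ref{lem:key} twice.
\end{proof}

\begin{proposition}\label{prop:torsion}
Let $S$ be $\eta$-small and let $g\in S^m$, where $m\ge1$ and $m\eta\le D^{-C_0}$. Then all eigenvalues of $g$ are roots of unity.
\end{proposition}

\begin{proof}
Otherwise, since $\det g=1$, the quotient of some two eigenvalues is not a root of unity. Take a large field $K$ containing the eigenvalues. By Lemma \ref{lem:avoid} there is a short vector $u$ for which both eigenvalues lie in $X$. We can then write $X=A\sqcup B$, with $A,B$ nonempty, so that no quotient $\lambda/\mu$ with $\lambda\in A$, $\mu\in B$ is a root of unity. At a finite place, \eqref{eq:proj} gives
\[
\log\|P_A\|_v\le D^2\sum_{\lambda\in A,\,\mu\in B}\Big(2Dt_v+\log^+|1-\lambda/\mu|_v^{-1}\Big).
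\]
Lemma \ref{lem:near} with $n=D^{C_1}$ shows that $\delta_f(P_A)\le O(D^5n^{-1}\log n)<1/4$. The same holds for $P_B$, contradicting Corollary \ref{cor:split}.
\end{proof}

\subsection{Roots of unity}\label{sub:roots}

Keep the setting of Section \ref{sub:one}, and assume that the eigenvalues of $g$ are roots of unity. Write $\lambda=\prod_p\lambda_p$, where $\lambda_p$ has order a power of the prime $p$. A \emph{$p$-line} is a class in $X$ for the relation ``$\lambda/\mu$ has order a power of $p$''. If $p\ne q$, a $p$-line and a $q$-line have at most one common point.

Let $\zeta\ne1$ be a root of unity and let $v|p$. Then $|1-\zeta|_v=p^{-1/\varphi(p^a)}$ if $\zeta$ has order $p^a$, and $|1-\zeta|_v=1$ otherwise. Therefore
\[
w(\zeta):=-\sum_{v\nmid\infty}m_v\log|1-\zeta|_v=
\begin{cases}\log p/\varphi(p^a)&\text{if $\zeta$ has prime power order $p^a$,}\\0&\text{otherwise.}\end{cases}
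\]
Call an operator on $E$ \emph{$v$-integral} if it is a polynomial in $g$ with coefficients in $\Ocal_v$. By the Cayley--Hamilton theorem the polynomial can be taken of degree less than $D$, so the operator has norm at most $e^{Dt_v}$. By \eqref{eq:proj},
\begin{equation}\label{eq:int}
P_A\text{ is $v$-integral if $v|p$ and $A$ is a union of $p$-lines.}
\end{equation}

\begin{lemma}\label{lem:jordan}
Suppose that $\ell(g)\le e^{-s}$, where $s\ge C_0\log D$. Then for all $\lambda\in X$,
\begin{equation}\label{eq:jordan}
\frac s4(b_\lambda-1)\le\sum_{\mu\in X\setminus\{\lambda\}}b_\mu\,w(\lambda/\mu).
\end{equation}
If $s\ge C\sqrt{D\log D}$ with $C$ large enough, then all $b_\lambda$ equal $1$.
\end{lemma}

\begin{proof}
We may assume $b_\lambda\ge2$. Let
\[
Y=(g-\lambda)^{b_\lambda-1}\prod_{\mu\ne\lambda}\Big(\frac{g-\mu}{\lambda-\mu}\Big)^{b_\mu}.
\]
Then $Yu=(g-\lambda)^{b_\lambda-1}u_\lambda\ne0$ and $\delta_f(Y)\le D\ell(g)+\sum_{\mu\neq\lambda} b_\mu w(\lambda/\mu)$. The right side of \eqref{eq:nil} is at most $2Dt_ve^{2t_v}$, so by concavity of the logarithm
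\[
\delta_\infty(Y)\le(b_\lambda-1)\big(\tfrac12\log(2D\ell(g))+\ell(g)\big)\le-(b_\lambda-1)s/3.
\]
Lemma \ref{lem:key} now gives \eqref{eq:jordan}.

At most $\varphi(p^a)$ of the quotients $\lambda/\mu$ have order $p^a$. Taking $x=3\sqrt{D\log D}$ and using Chebyshev's estimate, we find
\[
\sum_{\mu\ne\lambda}w(\lambda/\mu)\le\sum_{p^a\le x}\log p+\frac{2D\log x}x\ll\sqrt{D\log D}.
\]
If the largest $b_\lambda$ is at least $2$, then \eqref{eq:jordan} for that $\lambda$ gives $s\ll\sqrt{D\log D}$.
\end{proof}

Part (2) of the next lemma adapts an argument for permutations used by Babai and Seress \cite{BS}: if the order of an element has many prime factors, then one of its nontrivial powers has small support.

\begin{lemma}\label{lem:primes}
Suppose that all $b_\lambda$ equal $1$.
\begin{enumerate}
\item If $\lambda\mapsto\lambda_p$ is not constant on $X$, then some $p$-line has at least $(p-1)/(5\log p)$ points.
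\item Let $\Pcal$ be a set of primes, each dividing the order of some element of $X$. Suppose that none of these orders is divisible by more than $\omega\ge1$ primes of $\Pcal$. Then $|\Pcal|<5\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $N$ be the largest size of a $p$-line, let $A$ be a nonempty fibre of $\lambda\mapsto\lambda_p$, and let $B=X\setminus A$. For $q\ne p$ the set $A$ is a union of $q$-lines, so $P_A$ is $v$-integral at every finite $v\nmid p$. For $v|p$ the formula $P_A=\sum_{\lambda\in A}\prod_{\mu\ne\lambda}(g-\mu)/(\lambda-\mu)$ gives $\|P_A\|_v\le e^{Dt_v}p^{N/(p-1)}$. The same holds for $P_B$. By Corollary \ref{cor:split}, $D\ell(g)+N\log p/(p-1)\ge1/4$.

(2) For $p\in\Pcal$ let $Y_p$ act on $E_\lambda$ as the scalar $\lambda_p-1$. Then $Y_pu\ne0$. Also $Y_p=g^e-1$ for some integer $e\ge1$, so $\delta_f(Y_p)\le D\ell(g)$. For each $v|\infty$ we have $\sum_p|Y_pu|_{*v}^2\le4\omega|u|_{*v}^2$. If $|\Pcal|\ge5\omega$, the mean of the numbers $\delta_\infty(Y_p)$ is thus at most $\frac12\log\frac45<-\frac1{10}$, contradicting Lemma \ref{lem:key}.
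\end{proof}

\subsection{Prescribing primes}

Let $S$ be $\eta$-small. Let $I_p$ be the group of automorphisms of $\Qbar$ that fix all roots of unity of order prime to $p$. Call $p$ \emph{active} if some element of $I_p$ moves the trace of some element of $S^*$. Say that $p$ \emph{occurs in $g$} if it divides the order of an eigenvalue of $g$, with the convention that every prime divides an infinite order. Part (2) below is modelled on an argument of Burnside, Blichfeldt and Brauer for finite groups \cite{Bra}.

\begin{lemma}\label{lem:force}
Let $\Pcal$ be a finite set of primes.
\begin{enumerate}
\item All primes of $\Pcal$ occur in some $g\in S^m$, where $m=\prod_{p\in\Pcal}(2D^p)^2$.
\item If $\Pcal$ consists of $2n$ active primes, then at least $n$ of them occur in some $g\in S^m$, where $m=(2D)^{2n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an automorphism $\sigma_p$ of $\Qbar$ with $\sigma_p\zeta=\zeta^p$ for all roots of unity of order prime to $p$. Put $f_p(g)=\Tr(g^p)-\sigma_p\Tr g$. If $f_p(g)\ne0$, then $p$ occurs in $g$. The function $f_p$ is linear in $g^{\otimes p}\oplus\sigma_p(g)$, so it has size at most $2D^p$. By Lemma \ref{lem:escape} it suffices to show that $\prod_pf_p$ is not identically zero.

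Some $\gamma\in S^*$ has an eigenvalue of infinite order. Otherwise the eigenvalues would be roots of unity of bounded degree, so the trace would take finitely many values on $S^*$ and would be constant on the connected group $G$. Let $\lambda_1,\dots,\lambda_D$ be the eigenvalues of $\gamma$. After replacing $\gamma$ by a power, the group $\Lambda$ generated by all $\lambda_i$ and $\sigma_p\lambda_i$ is torsion-free, and so $\Z[\Lambda]$ is a domain. Each element $\sum_i[\lambda_i^p]-\sum_i[\sigma_p\lambda_i]$ of $\Z[\Lambda]$ is nonzero, because $p\sum_ih(\lambda_i)\ne\sum_ih(\lambda_i)$. Their product $\sum_\nu c_\nu[\nu]$ is therefore nonzero. By Vandermonde's determinant, $\prod_pf_p(\gamma^j)=\sum_\nu c_\nu\nu^j\ne0$ for some $j\ge1$.

(2) Choose $\tau_p\in I_p$ such that $f_p(g)=\Tr g-\tau_p\Tr g$ is not identically zero. This function has size at most $2D$, and $p$ occurs in $g$ whenever $f_p(g)\ne0$. Let $J$ be the Zariski closure of $\{(g,(\tau_pg)_p):g\in S^*\}$ in $G\times\prod_p\tau_p(G)$. It is a group that projects onto every factor, and $f_p$ extends to the regular function $\Tr x_0-\Tr x_p$ on $J$.

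Let $Z\le J$ be the finite subgroup of elements with scalar coordinates. Then $J/Z$ is a subdirect product of finitely many infinite simple groups. It is thus isomorphic to a product of some of them, and has no proper subgroup of finite index. Hence $J=ZJ^0$.

If $f_p$ vanishes on a component $zJ^0$ with $z\in Z$, then evaluation at $z$ gives $z_0=z_p$. It follows that $f_p$ vanishes on $J^0$, and on $z'J^0$ for every $z'\in Z$ with $z'_0=z'_p$. So the set of $z\in Z$ with $f_p|_{zJ^0}=0$ is empty or is a proper subgroup of $Z$. By averaging, there is a component on which at least $n$ of the $f_p$ are not identically zero. The product of $n$ such functions is nonzero on $J$, hence on $S^*$, and Lemma \ref{lem:escape} applies.
\end{proof}

We can now prove Theorem \ref{thm:main}. By Proposition \ref{prop:red}(1), it suffices to show that for $C$ large there is no $\eta$-small set $S\subset\SL_D(\Qbar)$ with
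\[
\eta\le\exp(-C\sqrt D\log^2D).
\]
Suppose that $S$ is one. Put $n=\lceil2\sqrt D\rceil$ and $Q=C_2\sqrt D\log D$. By Chebyshev's estimates we can fix an absolute $C_2$ so that $(Q,2Q]$ contains $2n+5$ primes $p$ that do not divide $D$ and satisfy $(p-1)/(5\log p)\ge n$. Either $2n$ of them are active or five of them are not.

In each case Lemma \ref{lem:force} will provide $g\in S^m$ with $\log m\ll\sqrt D\log^2D$. We then take a large field $K$ containing the eigenvalues of $g$, with the corresponding adelic norm. If $C$ is large, then $\ell(g)\le m\eta\le\sqrt\eta$, and:
\begin{itemize}
\item the eigenvalues of $g$ are roots of unity, by Proposition \ref{prop:torsion};
\item for any list of at most $2n$ eigenvalues there is a short vector $u$ whose set $X$ contains them, by Lemma \ref{lem:avoid};
\item for every short vector all $b_\lambda$ equal $1$, by Lemma \ref{lem:jordan}.
\end{itemize}

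\subsection{Case 1: $2n$ of the primes are active}

By Lemma \ref{lem:force}(2), we can choose $g$ in which $n$ of these primes occur. For each such $p$, the $p$-parts of the eigenvalues of $g$ are not all equal, because $\det g=1$ and $p\nmid D$. Choose $u$ so that $\lambda\mapsto\lambda_p$ is nonconstant on $X$ for all $n$ primes. By Lemma \ref{lem:primes}(1), $X$ contains $n$ lines, for distinct primes, with at least $n$ points each. Hence
\[
D\ge|X|\ge n^2-\binom n2>\frac{n^2}2\ge2D,
\]
a contradiction.

\subsection{Case 2: five of the primes are not active}

Let $\Pcal$ consist of five such primes. By Lemma \ref{lem:force}(1), we can choose $g$ in which all of them occur. For $p\in\Pcal$, the group $I_p$ fixes the traces of all positive powers of $g$, so it permutes the eigenvalues of $g$. If the order of an eigenvalue were divisible by two primes $p,q\in\Pcal$, its orbit under $\langle I_p,I_q\rangle$ would have at least $(p-1)(q-1)>D$ elements. So each order is divisible by at most one prime of $\Pcal$. Choose $u$ so that every $p\in\Pcal$ divides the order of an element of $X$. This contradicts Lemma \ref{lem:primes}(2) with $\omega=1$, and Theorem \ref{thm:main} is proved. \qed

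\section{Sharper estimates of the height gap}\label{sec:more}

In this section $F$ is as in Theorem \ref{thm:more}, $\eta>8d^7\hhat(F)$ is arbitrary, and $S$ is the $\eta$-small set given by Proposition \ref{prop:red}(2).

\begin{proof}[Proof of Theorem \ref{thm:more}(1)]
The function $\Tr g-D$ is not identically zero and has size at most $D+1$. So some $g\in S^{(D+1)^2}$ has an eigenvalue other than $1$. By hypothesis this eigenvalue is not a root of unity. Proposition \ref{prop:torsion} gives $(D+1)^2\eta>D^{-C_0}$, and $D\le d^2$.
\end{proof}

For the second part we need a better way to exclude Jordan blocks.

\begin{proposition}\label{prop:semisimple}
In the setting of Section \ref{sub:roots}, suppose that every element of $X$ has order at most $M$, where $M\ge\max(D,32)$. Put $L=\log_2M$. If $\ell(g)\le\exp(-CL^3)$ with $C$ large enough, then all $b_\lambda$ equal $1$.
\end{proposition}

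\begin{proof}
Let $\omega$ be the largest number of distinct prime factors of an integer up to $M$. Then $\omega\le L$ and $\omega\ll L/\log L$. For a finite set $T$ of primes, let
\[
X_T=\{\lambda\in X:\lambda_p\ne1\text{ for all }p\in T\},\qquad B(T)=\max_{\lambda\in X_T}b_\lambda,
\]
with $B(T)=0$ if $X_T$ is empty. We write $T\pm p$ for $T$ with $p$ added or removed. Let $\Delta_j$ be the family of $j$-element sets $T$ with $X_T\ne\emptyset$. Put $\Sigma_j=\sum_{T\in\Delta_j}B(T)$ and $\Sigma_{-1}=0$.

\smallskip
\emph{Step 1: choosing a family of sets.}
Let $T\in\Delta_j$, and take $\lambda\in X_T$ with $b_\lambda=B(T)$. The sum of $w(\lambda/\mu)$ over the other points $\mu$ of the $p$-line through $\lambda$ is at most $\sum_{a\ge1:\,p^a\le M}\log p\le L$. If $\lambda_p=1$, these points lie in $X_{T+p}$. There are at most $L$ primes with $\lambda_p\ne1$. For these primes the points lie in $X_T$, except possibly for one point with $\mu_p=1$ when $p\in T$. That point lies in $X_{T-p}$ and has $w(\lambda/\mu)\le\log p/(p-1)$. So \eqref{eq:jordan}, with $s=CL^3$, gives
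\[
\frac s4(B(T)-1)\le L^2B(T)+\sum_{p\in T}\frac{\log p}{p-1}B(T-p)+L\sum_{p\notin T}B(T+p).
\]
Summing over $T$ and using $\sum_{p\le M}\log p/(p-1)\ll L$, we obtain
\[
s(\Sigma_j-|\Delta_j|)\ll L^2\Sigma_j+L\Sigma_{j-1}+L(j+1)\Sigma_{j+1}.
\]

Let $\theta=c/L^2$, with $c>0$ a small absolute constant, and choose $j\in[0,\omega]$ maximizing $j!\,\theta^j\Sigma_j$. Then
\[
\Sigma_{j-1}\le j\theta\Sigma_j\quad\text{and}\quad(j+1)\Sigma_{j+1}\le\Sigma_j/\theta.
\]
If $C$ is large in terms of $c$, it follows that $\Sigma_j-|\Delta_j|\le\Sigma_j/8$. For $j=0$ this says that $B(\emptyset)=1$, as required. We assume $j\ge1$ and derive a contradiction.

At least $\frac34\Sigma_j$ sets $T\in\Delta_j$ have $B(T)=1$. The number of $T\in\Delta_j$ containing a prime $p$ with $LB(T-p)\ge p-1$ is at most
\[
\sum_{T\in\Delta_j}\sum_{p\in T}\frac{LB(T-p)}{p-1}\ll L(\log L)\Sigma_{j-1}\ll c\,\Sigma_j.
\]
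So for small $c$ the family
\[
\Acal=\{T\in\Delta_j:\ B(T)=1\text{ and }LB(T-p)<p-1\text{ for all }p\in T\}
\]
has at least $\Sigma_j/2$ members.

\smallskip
\emph{Step 2: an integral operator supported on $X_T$.}
Fix $T\in\Acal$ and $p\in T$, and write $b=B(T-p)$. Let $p^a$ be the largest power of $p$ up to $M$, and let $\Phi(y)=(y^{p^a}-1)/(y-1)$. The ring $\Z[y]/(\Phi,(y-1)^b)$ has $\Phi(1)^b\le2^{Lb}$ elements. Hence two distinct polynomials of degree at most $Lb$ with coefficients in $\{0,1\}$ have the same image in it. Their difference $\phi$ is congruent modulo $\Phi$ to a multiple $\psi_p\in\Z[y]$ of $(y-1)^b$.

Let $1\le i\le a$. At the primitive $p^i$-th roots of unity, $\psi_p$ agrees with $\phi$. It does not vanish there, since $\deg\phi<p-1$. These roots make up at least half of all $p^i$-th roots of unity, so by Parseval's identity the mean of $|\psi_p|^2$ over them is at most $2(Lb+1)\le4Lb$.

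For each $p\in T$ choose a positive integer $r_p$ prime to $p$. Let $Y$ act on $E_\lambda$ as the scalar $\prod_{p\in T}\psi_p(\lambda_p^{r_p})$, which is nonzero exactly when $\lambda\in X_T$. We claim that $Y$ is $v$-integral at every finite place $v$. Let $p$ now be the prime below $v$. By \eqref{eq:int}, it suffices to check the claim on each $p$-line. There the factors belonging to primes other than $p$ are constant algebraic integers. This settles the case $p\notin T$. It also settles the case of a line not contained in $X_{T-p}$, on which $Y=0$.

In the remaining case let $\zeta$ be the common value of $\lambda/\lambda_p$ on the line. For $\lambda$ on the line, the $v$-integral operator $\psi_p((g/\zeta)^{r_p})$ acts on $E_\lambda$ as the scalar $\psi_p(\lambda_p^{r_p})$. Indeed, if $\lambda_p\ne1$, then $\lambda\in X_T$ and $b_\lambda=1$. If $\lambda_p=1$, then $b_\lambda\le B(T-p)$ and both are zero. This proves the claim.

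Thus $\delta_f(Y)\le D\ell(g)$, and Lemma \ref{lem:key} gives $\delta_\infty(Y)\ge-1/10$. By Jensen's inequality, $\sum_{v|\infty}m_v|Yu|_{*v}^2/|u|_{*v}^2\ge1/2$. Averaging independently over the invertible residue classes $r_p$ modulo $p^a$, we get
\begin{equation}\label{eq:mass}
\frac12\le\nu(T)\prod_{p\in T}4LB(T-p),\quad\text{where}\quad
\nu(T)=\sum_{v|\infty}m_v\sum_{\lambda\in X_T}\frac{|u_\lambda|_v^2}{|u|_{*v}^2}.
\end{equation}

\smallskip
\emph{Step 3: averaging over $T$.}
Let $T$ be uniformly distributed in $\Acal$. Each $\lambda$ lies in $X_T$ for at most $\binom\omega j$ sets $T\in\Delta_j$, so
\[
\E\log\nu(T)\le\log\Big(\tbinom\omega j\big/|\Acal|\Big).
\]
Let $n(U)$ be the number of members of $\Acal$ containing a given $(j-1)$-element set $U$. List $T$ in a uniformly random order $p_1,\dots,p_j$. This list has entropy $\log(j!\,|\Acal|)$, and given the other entries, $p_i$ is uniform on $n(T-p_i)$ values. The sum of these conditional entropies is at most the total entropy (Han's inequality, a consequence of the chain rule). Hence
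\[
\E\sum_{p\in T}\log n(T-p)\le\log(j!\,|\Acal|).
\]
Finally, $\E\sum_{p\in T}B(T-p)/n(T-p)\le\Sigma_{j-1}/|\Acal|\le2j\theta$, so by concavity
\[
\E\sum_{p\in T}\log\frac{B(T-p)}{n(T-p)}\le j\log(2\theta).
\]
Take logarithms in \eqref{eq:mass} and apply these three bounds. We obtain
\[
\frac12\le j!\binom\omega j(8L\theta)^j\le(8\omega L\theta)^j\le(8c)^j,
\]
which is false for $c<1/16$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:more}(2)]
An eigenvalue of an element of $S^*$ has degree at most $d^2$ over $K_0$. If it is a root of unity of order $r$, then $\varphi(r)\le kd^2$, and so $r\le2\varphi(r)^2\le M:=2k^2d^4$. Define $L$ and $\omega$ as above, and let $\Pcal$ consist of the first $5\omega$ primes. Each of them is $O(L)$, so by Lemma \ref{lem:force}(1) they all occur in some $g\in S^m$ with $\log m\ll L^3$.

Suppose that $\eta\le\exp(-CL^3)$ with $C$ large. By Proposition \ref{prop:torsion} the eigenvalues of $g$ are roots of unity. Over a large field $K$ containing them, Lemma \ref{lem:avoid} gives a short vector for which every $p\in\Pcal$ divides the order of an element of $X$. All $b_\lambda$ equal $1$ by Proposition \ref{prop:semisimple}. This contradicts Lemma \ref{lem:primes}(2). Hence $8d^7\hhat(F)\ge\exp(-CL^3)$, and $L\ll\log(kd)$.
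\end{proof}

\begin{remark}
For $F\subset\GL_d(\Z)$ only the archimedean place contributes to $\hhat(F)$. So if $\langle F\rangle$ is not virtually solvable, the joint spectral radius of $F$ is at least $1+\exp(-C\log^3d)$.
\end{remark}

\end{document}
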